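\documentclass[journal,12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ph}{phase}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Phase Retrieval from a Single Diffraction Pattern by Alternating Minimization with Random Initialization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a vector in $\C^n$ from one diffraction pattern with $m$ pixels, recorded after the light has crossed three lenses and two random phase plates. We prove that if $m\geq Mn$ for an absolute constant $M$, then with high probability the unmodified Gerchberg--Saxton algorithm recovers every signal from almost every starting point, with an error of at most four times the noise level. On the same event, the amplitude loss has no spurious local minimum, a spectral start gives recovery in nearly linear time, and PhaseLift is uniformly stable. This gives guarantees at constant oversampling for the structured random model of Hu, Tachella, Unser and Dong. The convergence theorem fails if the first lens is removed, and it fails for any large number of phase plates used in parallel. The main step is to show that two phase plates make the coordinates of every vector in an incoherent subspace of proportional dimension approximately Gaussian.
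\end{abstract}

\section{Introduction}
\IEEEPARstart{I}{n} phase retrieval, an unknown vector $z\in\C^n$ must be found, up to a global phase, from the magnitudes
\[
y_j=|a_j^*z|,\qquad j=1,\dots,m,
\]
where $a_1^*,\dots,a_m^*$ are the rows of a known matrix $A$. The oldest method for this task is the alternating minimization algorithm of Gerchberg and Saxton \cite{GS,Fienup}. In optics it is commonly started at random, and $A$ is made of Fourier transforms (lenses) and diagonal matrices (thin plates). This article proves that the algorithm succeeds in such a setting, from one exposure with $O(n)$ pixels.

Most of the existing theory assumes that the $a_j$ are independent Gaussian vectors. The convex program PhaseLift then recovers all signals stably from $O(n)$ measurements \cite{CL}. Several nonconvex losses have no spurious minima \cite{SQW,CHLW,McRae}, and in the real case gradient descent converges from a random start \cite{CCFM}. Alternating minimization was analyzed with resampling in \cite{NJS}. Waldspurger \cite{Wald} proved its convergence from a spectral start when $m\geq Mn$, and conjectured that a random start is enough. Zhang \cite{Zhang}, whose paper is our starting point, proved convergence from a random start when $m/\log^3m\geq Mn^{3/2}\log^{1/2}n$.

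Less is known for Fourier measurements. In the coded diffraction model \cite{CLS}, one pattern is recorded for each of several random masks. Huang and Li \cite{HL} showed that PhaseLift recovers a fixed signal from $O(\log n)$ patterns, which is the optimal order in their model. With as many patterns, Cai, Jin, Wu and Xia \cite{CJWX} obtained stability up to a factor $\log^2n$, and a benign landscape after lifting to $O(\log^5n)$ columns. For alternating minimization with one or two patterns, Chen, Fannjiang and Liu \cite{CFL} proved local convergence.

Hu, Tachella, Unser and Dong \cite{HTUD} proposed to place the masks in series, separated by lenses, and to record a single pattern. In experiments, a short cascade performs as well as a dense random matrix \cite{HTUD,HMTUD,HBGUD}. The survey \cite[Section 6.2]{Phasebook} asks for rigorous reconstruction guarantees for these matrices at the optimal oversampling ratio.

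The obstacle is that such a matrix contains only $O(m)$ random numbers and has no rotational invariance. The conditioning argument of \cite{Zhang} does not apply. A direct net argument also fails, because a vector that is localized at a plate sees very little of its randomness. Uniform estimates for related matrices lose logarithmic factors or require sparsity \cite{AR,CN,DMS}. The closest one, by Cherapanamjeri and Nelson \cite{CN}, shows that $O(\log^5n)$ parallel Hadamard blocks with Gaussian masks give every input an approximately Gaussian output. They also show that order $\log n$ blocks are necessary.

Our main technical contribution is that two plates in series give this uniform Gaussian behavior with no logarithmic loss. We then show that this property alone forces alternating minimization to converge from almost every start. The resulting oversampling is optimal up to a constant factor, which we do not compute. We borrow Maurey's sampling argument, as used in \cite{RV}, and the idea of revealing a mask one scale at a time \cite{CN}. The deterministic part uses negative curvature in the direction of the signal \cite{SQW}, local contraction as in \cite{Wald}, and the stable manifold argument of \cite{LSJR}. Since the iteration is discontinuous, we supplement the last of these with a volume argument.

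Section~\ref{sec:main} describes the model and states the results. Section~\ref{sec:proof} proves the recovery theorem, and Section~\ref{sec:neg} proves that it fails for simpler architectures.

\subsection{Notations}
We write $\ip uv=u^*v$, and $\|\cdot\|$ is the Euclidean or operator norm. The Frobenius and nuclear norms are $\|\cdot\|_F$ and $\|\cdot\|_*$. We set $\dist(x,z)=\min_{\psi\in\R}\|x-e^{i\psi}z\|$, $\ph(w)=w/|w|$ and $\ph(0)=1$. Modulus and phase act entrywise on vectors, and $P_S$ is the projection on the coordinates in $S$. The letters $C,c$ denote positive absolute constants that may change between occurrences. Any other dependence is shown by a subscript.

The \emph{height} of $v\in\C^m$ is $\hgt(v)=\sqrt m\|v\|_\infty$. The map $\chi_\lambda$ projects each coordinate onto the disc of radius $\lambda/\sqrt m$. A set $S\subset\{1,\dots,m\}$ is \emph{$\lambda$-thin} if $|S|\leq 9m/\lambda^2$.

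\subsection{Algorithm and Main Result}\label{sec:main}
Let $F$ be the $m\times m$ unitary discrete Fourier transform in one or two dimensions. A \emph{diffuser} is a diagonal matrix whose diagonal entries are independent, have modulus one and have mean zero. Uniform phases and random signs are examples. Let $O$ be a zero-padding matrix, formed by $n$ distinct columns of the $m\times m$ identity. For independent diffusers $D_0,D_1,D_2$, we consider
\begin{equation}\label{eq:model}
A=\sqrt m\,FD_2FD_1V,\qquad V=FO\quad\text{or}\quad V=FD_0W,
\end{equation}
where $W\in\C^{m\times n}$ is any isometry independent of the diffusers. In the terminology of \cite{HMTUD,HBGUD}, the first choice has $2.5$ layers, and the second covers every deeper cascade.

Since $A^*A=mI$, alternating minimization is the iteration
\begin{equation}\label{eq:alg}
x^{(k+1)}=T(x^{(k)}),\qquad T(x)=\frac1m\sum_{j=1}^my_j\ph(a_j^*x)\,a_j .
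\end{equation}

\begin{thm}\label{thm:main}
There are absolute constants $M,c>0$ such that, for $m\geq Mn$, the matrix \eqref{eq:model} has the following properties with probability at least $1-\exp(-cm^{1/10})$. They hold simultaneously for all nonzero $z\in\C^n$ and all $y\in[0,\infty)^m$ with noise level
\[
\nu:=m^{-1/2}\big\|y-|Az|\big\|\leq c\|z\|.
\]
\begin{enumerate}
\item[(i)] For Lebesgue almost every $x^{(1)}\in\C^n$, the iterates \eqref{eq:alg} converge to a point $x^{(\infty)}$ with $\dist(x^{(\infty)},z)\leq4\nu$. For all large $k$, they satisfy $\dist(x^{(k+1)},z)\leq\frac34\dist(x^{(k)},z)+\nu$.
\item[(ii)] Every local minimizer $x$ of $\||Ax|-y\|^2$ satisfies $\dist(x,z)\leq4\nu$.
\item[(iii)] Let $g$ be uniform on the unit sphere, and put
\begin{equation}\label{eq:Y}
Y=\frac1m\sum_{j:\ y_j\geq\|y\|/\sqrt m}a_ja_j^*,\qquad x^{(1)}=Y^{\lceil M\log m\rceil}g .
\end{equation}
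With probability at least $1-1/m$ over $g$, we have $\dist(x^{(k)},z)\leq(3/4)^{k-1}\|z\|+4\nu$ for all $k\geq2$.
\item[(iv)] Every positive semidefinite matrix $X$ satisfies $\|X-zz^*\|_*\leq\frac4m\sum_j\big|a_j^*Xa_j-|a_j^*z|^2\big|$.
\end{enumerate}
\end{thm}

The map $T$ is invariant under positive scaling. So for noiseless data, (i) says that a uniform start on the sphere gives exact recovery with conditional probability one. Part (i) does not bound the number of iterations before the linear rate begins. Part (iii), whose start is a form of the null initialization of \cite{CFL}, does give a running time. For $V=FO$, each step costs six fast Fourier transforms, so relative accuracy $\eta$ costs $O(m\log m\log(m/\eta))$ operations. Part (iv) is the analogue of the Gaussian guarantee for PhaseLift \cite{CL}.

The next theorem shows that the architecture matters.

\begin{thm}\label{thm:neg}
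(a) Let $F$ be one-dimensional, and let $O$ consist of the first $n$ columns of the identity. Let $A=\sqrt mFD_2FD_1O$, where $D_1,D_2$ are arbitrary diagonal unitary matrices. For each $\eta>0$ there is $c_\eta>0$ such that, if $m\leq c_\eta n\log m$, then there are unit vectors $z,z'$ with $\dist(z,z')\geq1$ and $\||Az|-|Az'|\|\leq\eta\sqrt m$.

(b) Let $F$ have size $n$, and let $A$ be the stack of the blocks $\sqrt nFD_1,\dots,\sqrt nFD_L$, with independent diffusers. Let $z=n^{-1/2}(1,\dots,1)$ and $y=|Az|$. If $n,L\geq C$, then with probability at least $1-Ce^{-n}$ there is a nonempty open set of starting points whose iterates satisfy $|\ip z{x^{(k)}}|\leq\frac12\|x^{(k)}\|$ for all $k$.
\end{thm}

In case (a), $y=|Az'|$ is exact data for $z'$ and slightly noisy data for $z$, so (i) cannot hold when $\eta$ is small. Thus $2.5$ layers cannot be replaced by $2$ or $1.5$ in Theorem~\ref{thm:main}. In case (b), (i) fails without noise, however large the number of patterns is.

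\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Section~\ref{sec:reduced} splits the theorem into a probabilistic statement and a deterministic one. Section~\ref{sec:mainproof} derives both from five lemmas, which are proved in Section~\ref{sec:lemmas}. General tools are collected in Section~\ref{sec:aux}.

\subsection{A Reduced Form of Theorem~\ref{thm:main}}\label{sec:reduced}
We compare the empirical distribution of the entries of $Ax$ with $CN(0,\|x\|^2)$ through the quantity
\[
\Delta(A)=\sup_{\|x\|\leq1}\Big|\frac1m\sum_{j=1}^m e^{i\Re(a_j^*x)}-e^{-\|x\|^2/4}\Big|.
\]

\begin{thm}\label{thm:random}
There is an absolute constant $\mu_0>0$ with the following property. Let $V\in\C^{m\times n}$ be a fixed isometry whose rows have squared norm at most $\mu\leq\mu_0$. Then $A=\sqrt mFD_2FD_1V$ satisfies $\Delta(A)\leq C\mu^{1/100}$ with probability at least $1-\exp(-cm^{1/10})$.
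\end{thm}

\begin{thm}\label{thm:det}
There is an absolute constant $\epsilon>0$ such that, if $A^*A=mI$ and $\Delta(A)\leq\epsilon$, then (i)--(iv) hold for all $z\neq0$ and $y\in[0,\infty)^m$ with $\nu\leq\epsilon\|z\|$. In (iii), $M$ is any sufficiently large absolute constant.
\end{thm}

These two statements imply Theorem~\ref{thm:main}. For $V=FO$ we take $\mu=n/m$. For $V=FD_0W$, we apply Lemma~\ref{lem:chaos} with $P=WW^*$. The diagonal entries of $F\diag(P)F^*$ equal $n/m$, so we may take $\mu=n/m+m^{-9/20}$ with probability at least $1-\exp(-cm^{1/10})$. In both cases $\mu$ is as small as we wish when $M$ is large.

Theorem~\ref{thm:det} also covers the Gaussian model of \cite{Wald,Zhang}. There, for $m\geq Mn$, Hoeffding's inequality on a net and the usual singular value bounds make $\Delta(A)$ and $\|A^*A/m-I\|$ small with probability $1-e^{-cm}$. Replacing $A$ by $A(A^*A/m)^{-1/2}$ is a change of variables in the algorithm, as noted in \cite{Zhang}, and it changes $\Delta$ by at most $\|A^*A/m-I\|$.

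\subsection{Main Proof}\label{sec:mainproof}
We begin with Theorem~\ref{thm:random}. Put $U=FD_1V$. The vector $Ux$ may have large entries, and the concentration provided by $D_2$ is weak on them. We show that the entries of each size can be chosen in so few ways that this weak concentration is enough.

Since $\mu\geq n/m\geq1/m$, the dimension $m$ is large when $\mu_0$ is small. Choose an integer $J\geq2$ and scales $\lambda_0,\lambda_1,\dots$ such that
\begin{equation}\label{eq:scales}
\lambda_{s+1}=\lambda_s^{6/5},\qquad \mu^{-1/4}\leq\lambda_1<\mu^{-3/10},\qquad\lambda_{J-1}=m^{1/4}.
\end{equation}
Then $\lambda_J=m^{3/10}$, $\lambda_0\geq\mu^{-5/24}$ and $\lambda_{s+1}\geq2\lambda_s$. In particular $J\leq C\log m$, and $\sum_{t\geq s}\lambda_t^{-a}\leq C_a\lambda_s^{-a}$ for $a>0$.

\begin{lemma}\label{lem:thin}
With probability at least $1-\exp(-cm^{1/10})$ over $D_1$, both of the following hold.
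\begin{enumerate}
\item[(a)] If $1\leq s<J$, $S$ is $\lambda_s$-thin, $\|h\|\leq2$ and $\hgt(Vh)\leq2\lambda_s^{3/2}$, then
\[
\|P_SUh\|\leq20\sqrt\mu\,\|h\|+C\lambda_s^{-1/20}.
\]
\item[(b)] If $S$ is $\lambda_J$-thin, then $\|P_SU\|^2\leq\mu+9m^{-1/20}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:decomp}
Fix $D_1$ in the event of Lemma~\ref{lem:thin}. To each $x$ with $\|x\|\leq1$ one can assign vectors $v_0,\dots,v_{J-1}\in\C^m$ with disjoint supports such that
\[
\Big\|Ux-\sum_sv_s\Big\|\leq C\mu^{1/80},\qquad\hgt(v_s)\leq\lambda_{s+1}.
\]
Moreover, as $x$ varies, $(v_s,\dots,v_{J-1})$ takes at most $e^{H_s}$ values, where $H_s=Cm\lambda_s^{-5/2}$.
\end{lemma}

The case $L>1$ of the next lemma is used only in Section~\ref{sec:neg}.

\begin{lemma}\label{lem:second}
For independent diffusers $D^{(1)},\dots,D^{(L)}$, define the $1$-Lipschitz function
\[
\Phi(v)=\frac1{Lm}\sum_{l=1}^L\sum_{k=1}^m\exp\big(i\sqrt m\Re(FD^{(l)}v)_k\big),\qquad v\in\C^m.
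\]
Let $p,q$ be fixed vectors with disjoint supports, $\|q\|\leq R$ and $\hgt(q)\leq\lambda$. For $t\geq1$, with probability at least $1-Ce^{-t}$,
\[
\big|\Phi(p+q)-e^{-\|q\|^2/4}\Phi(p)\big|\leq\frac{C_R\lambda}{\sqrt m}\Big(1+\sqrt{t/L}\Big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Fix $D_1$ as in Lemma~\ref{lem:decomp}. Put $p_s=\sum_{t\geq s}v_t$, so that $p_J=0$. For small $\mu_0$, we have $\|v_s\|\leq\|p_0\|\leq2$. Apply Lemma~\ref{lem:second} with $L=1$, $D^{(1)}=D_2$ and $t=2H_s$ to every possible pair $(p,q)=(p_{s+1},v_s)$. Since $H_s\geq m^{3/8}$, the total failure probability is at most $CJ\exp(-m^{3/8})$. Outside this event, for all $x$ and $s$,
\[
\big|\Phi(p_s)-e^{-\|v_s\|^2/4}\Phi(p_{s+1})\big|\leq C\lambda_s^{6/5}\lambda_s^{-5/4}=C\lambda_s^{-1/20}.
\]
We have $\Phi(0)=1$ and $\|p_0\|^2=\sum_s\|v_s\|^2$. Iterating the inequality therefore gives
\[
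\big|\Phi(p_0)-e^{-\|p_0\|^2/4}\big|\leq C\lambda_0^{-1/20}\leq C\mu^{1/96}.
\]
Replacing $p_0$ by $Ux$ changes the left side by at most $C\mu^{1/80}$. Since $\|Ux\|=\|x\|$, the theorem follows.
\end{proof}

We turn to Theorem~\ref{thm:det}. By scaling, assume $\|z\|=1$. Define the convex function
\[
\phi(x)=\frac1m\sum_jy_j|a_j^*x|,\qquad\text{so that}\qquad\frac1m\big\||Ax|-y\big\|^2=\|x\|^2-2\phi(x)+\frac{\|y\|^2}m .
\]
For all $x,x'$,
\begin{equation}\label{eq:support}
\Re\ip{T(x)}{x'}\leq\phi(x'),\qquad\text{with equality when }x'=x .
\end{equation}
Let $\mathcal I=\{j:y_j>0,\ a_j\neq0\}$. We call $x\neq0$ \emph{regular} if $a_j^*x\neq0$ for all $j\in\mathcal I$. Identify $\C^n$ with $\R^{2n}$. Near a regular point, $\phi$ is smooth, $T=\nabla\phi$, and
\begin{gather}
\nabla^2\phi(x)[h,h]=\frac1m\sum_{j\in\mathcal I}\frac{y_j}{|a_j^*x|^3}\Big(\Im\big(\overline{a_j^*x}\;a_j^*h\big)\Big)^2,\label{eq:hess}\\
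\nabla^2\phi(x)[h,h]+\nabla^2\phi(x)[ih,ih]=\frac1m\sum_{j\in\mathcal I}\frac{y_j|a_j^*h|^2}{|a_j^*x|}.\label{eq:trace}
\end{gather}
A \emph{stable fixed point} is a regular $x$ with $T(x)=x$ and $\nabla^2\phi(x)\preceq I$.

\begin{lemma}\label{lem:geometry}
There are absolute constants $0<\delta<1$ and $0<\epsilon\leq\delta/4$ such that the following hold whenever $A^*A=mI$, $\Delta(A)\leq\epsilon$, $\|z\|=1$ and $\nu\leq\epsilon$.
\begin{enumerate}
\item[(a)] If $x\neq0$ and $\Im(\overline{a_j^*x}\;a_j^*h)=0$ for all $j\in\mathcal I$, then $h\in\R x$.
\item[(b)] If $\dist(x,z)\leq\delta$, then $\dist(T(x),z)\leq\frac34\dist(x,z)+\nu$.
\item[(c)] Every stable fixed point satisfies $\dist(x,z)<\delta$.
\item[(d)] The matrix in \eqref{eq:Y} satisfies $\|Y-e^{-1}(I+zz^*)\|\leq\delta/100$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ae}
If conclusion (a) of Lemma~\ref{lem:geometry} holds, then for almost every $x^{(1)}$ the iterates converge to a stable fixed point.
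\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
By parts (c) and (b) of Lemma~\ref{lem:geometry}, a stable fixed point satisfies $\dist(x,z)<\delta$ and then $\dist(x,z)\leq4\nu$. Together with Lemma~\ref{lem:ae} and part (b), this gives (i).

For (ii), let $x$ be a local minimizer of $f=\|\cdot\|^2-2\phi$. Suppose that $a_j^*x=0$ for some $j\in\mathcal I$. By convexity of the other terms of $\phi$, for small $t>0$,
\[
f(x+ta_j)+f(x-ta_j)-2f(x)\leq(2t^2-4ty_j/m)\|a_j\|^2<0,
\]
which is impossible. Since $\mathcal I$ is nonempty by part (a), $x$ is regular. The first and second order conditions now say that $x$ is a stable fixed point.

For (iii), part (d) shows that the top eigenvalue of $Y$ is at least $2/e-0.01$ and that the others lie in $[0,1/e+0.01]$. Let $v$ be a top unit eigenvector. Projecting its eigenvalue equation onto $z^\perp$ gives $\dist(v,z)\leq\delta/2$. With probability at least $1-n/m^2$, we have $|\ip vg|\geq1/m$. For large $M$, it follows that $\dist(x^{(1)}/\|x^{(1)}\|,z)\leq\delta$. Now apply part (b) repeatedly, which is allowed because $\nu\leq\delta/4$.

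For (iv), the matrix $Z=X-zz^*$ has at most one negative eigenvalue. If it has none, then $\|Z\|_*=\tr Z=\frac1m\sum_ja_j^*Za_j$ and we are done. Otherwise, let $h$ be a unit eigenvector for that eigenvalue, so that $\|Z\|_*=\tr((I-2hh^*)Z)$. Let $Y_h$ be the matrix \eqref{eq:Y} for the data $|Ah|$, and put $Q=3I-2eY_h$. By part (d), $\|Q-(I-2hh^*)\|\leq0.06$. Also $Q=\frac1m\sum_jc_ja_ja_j^*$ with $|c_j|\leq3$. Hence $0.94\|Z\|_*\leq\tr(QZ)\leq\frac3m\sum_j|a_j^*Za_j|$.
\end{proof}

\subsection{Proof of the Main Lemmas}\label{sec:lemmas}
\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Let $P=VV^*$ and $B=D_1PD_1^*-\diag(P)$. Then $UU^*=F\diag(P)F^*+FBF^*$. The first term has norm at most $\mu$. By Lemma~\ref{lem:chaos}, with the required probability, the entries of the second are at most $m^{-9/20}$ in modulus. A $\lambda_J$-thin set has at most $9m^{2/5}$ elements, and (b) follows.

For (a), fix $\lambda=\lambda_s\leq m^{1/4}$ and put
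\[
k=\lceil m\lambda^{-7/2}\rceil,\qquad H=k\log\frac{25m}k,\qquad\rho=\frac{\lambda^{13/8}}{\sqrt m},\qquad\sigma^2=\frac{36\lambda^{3/2}}m .
\]
Then $H\geq m^{1/8}$, $H\rho^2\leq C\lambda^{-1/4}\log\lambda\leq C\lambda^{-1/5}$, and $m\sigma^4\leq C\rho^2$.

\emph{Step 1: sampling.} We must bound $|\ip u{Uh}|=|\ip a{D_1Vh}|$, where $u$ is a unit vector with $\lambda$-thin support and $a=F^*u$. We have $\|u\|_1\leq3\sqrt m/\lambda$. Apply Lemma~\ref{lem:maurey} to the columns of $F^*$, with $R=3\sqrt m/\lambda$. Each sample has entries of modulus $6/\lambda$. So the average $\tilde a$ of $k$ samples satisfies
\[
\E'\tilde a=a,\qquad\E'|\tilde a_j-a_j|^2\leq\sigma^2,
\]
where $\E'$ refers to the sampling only. Put $p=\chi_{\rho\sqrt m}(\tilde a)$ and $b=\E'p$. The vector $p$ lies in a set $\mathcal P$ of at most $e^H$ vectors, and $\mathcal P$ depends on neither $u$ nor $D_1$. By Lemma~\ref{lem:chaos} with $t=3H$, with probability at least $1-Ce^{-H}$, all $p,p'\in\mathcal P$ satisfy
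\begin{equation}\label{eq:net}
|p^*Bp'|\leq C\sqrt H\Big(\sum_{j,l}|p_j|^2|P_{jl}|^2|p'_l|^2\Big)^{1/2}+CH\rho^2 .
\end{equation}
We assume this for each of the $J-1$ scales. The rest of the proof holds for all $u$ and $h$.

\emph{Step 2: replacing $a$ by $b$.} We have $(r-\rho/2)_+\leq r^2/(2\rho)$ for $r\geq0$. Hence
\[
|a_j-b_j|\leq\E'(|\tilde a_j|-\rho)_+\leq(|a_j|-\rho/2)_++\frac{\sigma^2}{2\rho}.
\]
As a vector indexed by $j$, the first term on the right has $\ell_2$ norm at most $1$ and $\ell_1$ norm at most $1/(2\rho)$. The second has $\ell_2$ norm $18\lambda^{-1/8}$. Therefore $\|b\|\leq20$, and
\begin{equation}\label{eq:ab}
|\ip{a-b}{D_1Vh}|\leq\frac{\|Vh\|_\infty}{2\rho}+18\lambda^{-1/8}\|h\|\leq37\lambda^{-1/8}.
\end{equation}

\emph{Step 3: the contribution of $b$.} Let $p'$ be an independent copy of $p$, so that $b^*Bb=\E'p^*Bp'$. Put $w_j=\E'|p_j|^2\leq\min(\rho^2,|a_j|^2+\sigma^2)$. The symmetric matrix $(|P_{jl}|^2)$ has row sums $P_{jj}\leq1$, so
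\[
\sum_{j,l}w_j|P_{jl}|^2w_l\leq\sum_jw_j^2\leq2\rho^2+2m\sigma^4\leq C\rho^2 .
\]
By \eqref{eq:net} and Jensen's inequality, $|b^*Bb|\leq C\sqrt{H\rho^2}+CH\rho^2\leq C\lambda^{-1/10}$. Thus
\[
\|V^*D_1^*b\|^2=b^*\diag(P)b+b^*Bb\leq400\mu+C\lambda^{-1/10}.
\]
Since $|\ip b{D_1Vh}|\leq\|V^*D_1^*b\|\,\|h\|$, this and \eqref{eq:ab} prove (a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
The factor $\sqrt\mu$ in Lemma~\ref{lem:thin} does not decay with $s$, and the number of scales is unbounded. We therefore split $x$ into pieces whose squared norms are summable.

\emph{Step 1: successive projections.} Define the norm $N(w)=\max(\hgt(Vw),\hgt(Uw))$ on $\C^n$, and let $N^*$ be its dual norm. The unit ball of $N^*$ is $\sqrt m$ times the absolutely convex hull of the $2m$ columns of $V^*$ and $U^*$. These columns have norm at most one.

Set $r_{J+2}=x$. For $s=J+1,\dots,0$, let $r_s$ be the Euclidean projection of $r_{s+1}$ onto the convex set $\{N\leq\lambda_s\}$, and put $h_s=r_{s+1}-r_s$. Optimality of the projection gives $\Re\ip{h_s}{r_s}=\lambda_sN^*(h_s)$. Hence
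\[
\|r_{s+1}\|^2=\|r_s\|^2+\|h_s\|^2+2\lambda_sN^*(h_s).
\]
Summing these identities, we obtain
\begin{equation}\label{eq:LP}
\|r_s\|\leq1,\qquad\sum_s\|h_s\|^2\leq1,\qquad N^*(x-r_s)\leq\sum_{t\geq s}N^*(h_t)\leq\frac1{2\lambda_s}.
\end{equation}

\emph{Step 2: approximation from small sets.} For $1\leq s<J$, apply Lemma~\ref{lem:maurey} to $x-r_{s+2}$, with $R=\sqrt m/(2\lambda_{s+2})$ and $k=\lceil m\lambda_s^{-13/5}\rceil$. The mean squared error is at most $4R^2/k$. So there is a vector $\xi_s$ with
\[
\|x-r_{s+2}-\xi_s\|\leq\lambda_s^{13/10}/\lambda_{s+2}=\lambda_s^{-7/50},\qquad\|\xi_s\|\leq3.
\]
It lies in a set of at most $\exp(Cm\lambda_s^{-5/2})$ vectors that does not depend on $x$. Put $\xi_J=0$. Let $\xi_0$ be a point within $\mu$ of $x$ in a fixed net of the unit ball. The logarithm of the size of this net can be taken to be at most $2n\log(3/\mu)\leq Cm\mu^{3/4}\leq Cm\lambda_0^{-5/2}$.

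For $1\leq s\leq J$, let $E_s$ be the maximum of $\|P_SU(x-\xi_s)\|$ over $\lambda_s$-thin sets $S$. For $s<J$, write
\[
x-\xi_s=(x-r_{s+2}-\xi_s)+(r_{s+2}-r_{s-1})+r_{s-1}.
\]
The middle term equals $h_{s-1}+h_s+h_{s+1}$. It has norm at most $2$ and $N$-norm at most $2\lambda_s^{36/25}\leq2\lambda_s^{3/2}$, so Lemma~\ref{lem:thin}(a) applies to it. The last term satisfies $\|P_SUr_{s-1}\|\leq3\lambda_{s-1}/\lambda_s=3\lambda_s^{-1/6}$. Hence
\[
E_s\leq20\sqrt\mu\,\|h_{s-1}+h_s+h_{s+1}\|+C\lambda_s^{-1/20}.
\]
Lemma~\ref{lem:thin}(b) bounds $E_J$. Using \eqref{eq:LP}, we conclude that
\begin{equation}\label{eq:Es}
\sum_{s=1}^JE_s^2\leq C\big(\mu+\lambda_1^{-1/10}+m^{-1/20}\big)\leq C\mu^{1/40}.
\end{equation}

\emph{Step 3: disjoint supports.} Write $u=Ux$ and $u^s=U\xi_s$. Assign the coordinate $j$ to $S_s$ if $s$ is the largest index in $\{1,\dots,J\}$ with $|u^s_j|>\lambda_s/\sqrt m$. Assign it to $S_0$ if there is no such index. Then $S_J$ is empty, and $S_s$ is $\lambda_s$-thin for $s\geq1$. Define
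\[
v_s=P_{S_s}\chi_{\lambda_{s+1}}(u^s),\qquad0\leq s<J.
\]
The tuple $(v_s,\dots,v_{J-1})$ is determined by $(\xi_s,\dots,\xi_{J-1})$, which gives the stated count.

Let $j\in S_s$. Clipping is a contraction and $|u_j^{s+1}|\leq\lambda_{s+1}/\sqrt m$, so
\begin{align*}
|u_j-(v_s)_j|&\leq|u_j-u^s_j|+\big(|u_j|-\lambda_{s+1}/\sqrt m\big)_+\\
&\leq|u_j-u_j^s|+|u_j-u_j^{s+1}|\,\mathbf 1\{|u_j|>\lambda_{s+1}/\sqrt m\}.
\end{align*}
The indicator is supported on a $\lambda_{s+1}$-thin set. Therefore $\|u-\sum_sv_s\|^2\leq2\mu^2+4\sum_{s=1}^JE_s^2$, and \eqref{eq:Es} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:second}]
Condition on the diffuser entries outside the support of $q$. This fixes $\Phi(p)$. Call the remaining entries $d=(d_{lj})$, and let them range over the unit polydisc. For $\omega\in\{1,i\}$, consider
\[
G(d)=\Re\big(\omega\Phi(p+q)\big)+\frac1{2L}\sum_{l,j}|d_{lj}q_j|^2 .
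\]
By Parseval's identity, the second derivative of the first term in a direction $\zeta$ is at least $-L^{-1}\sum_{l,j}|\zeta_{lj}q_j|^2$. So $G$ is convex. It is also Lipschitz with constant $(1+R)\lambda/\sqrt{Lm}$. The second term of $G$ is constant when all $|d_{lj}|=1$. By Lemma~\ref{lem:tal}, with probability at least $1-Ce^{-t}$, $\Phi(p+q)$ is within $C_R\lambda\sqrt{t/(Lm)}$ of its conditional mean.

To compute this mean, fix $l$ and put $\alpha_{kj}=\sqrt mF_{kj}q_j$, so that $|\alpha_{kj}|=|q_j|$. The conditional mean of the $(l,k)$ term of $\Phi(p+q)$ is the corresponding term of $\Phi(p)$ multiplied by
\[
\prod_j\E e^{i\Re(\alpha_{kj}d_{lj})}=\exp\Big(-\frac12\sum_j\E\big(\Re(\alpha_{kj}d_{lj})\big)^2\Big)+O\Big(\sum_j|q_j|^3\Big).
\]
The error term is $O(R^2\lambda/\sqrt m)$. The exponent is nonpositive and equals $-(\|q\|^2+\Re\beta_k)/4$, where $\beta_k=\sum_j\alpha_{kj}^2\E d_{lj}^2$. Put $w_j=q_j^2\E d_{lj}^2$. Then $\beta_k=\sqrt m(Fw)_{2k}$, where frequencies are doubled in the underlying group. Doubling is at most four-to-one, so
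\[
\frac1m\sum_k|\beta_k|^2\leq4\|w\|^2\leq4R^2\lambda^2/m.
\]
The conditional mean is therefore within $C_R\lambda/\sqrt m$ of $e^{-\|q\|^2/4}\Phi(p)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
In each part we argue by contradiction, using a sequence of counterexamples with $\epsilon\to0$. The dimensions may vary along the sequence. We pass to a subsequence on which the inner products of the unit vectors involved converge, and write $G_z,G_x,\dots$ for the Gaussian limits in Lemma~\ref{lem:limit}. Since $\nu\to0$, we may replace $y_j$ by $|a_j^*z|$ in any average $\frac1m\sum_jy_jw_j$ for which $\frac1m\sum_j|w_j|^2$ is bounded.

(a) We may take $x,h$ to be unit vectors with $\Re\ip xh=0$. The average of $y_j\min(1,|\Im(\overline{a_j^*x}\,a_j^*h)|)$ is zero. In the limit, $\Im(\overline{G_x}G_h)=0$ almost surely. But $G_h=itG_x+\sqrt{1-t^2}\,G$, with $t\in[-1,1]$ and $G\sim CN(0,1)$ independent of $G_x$. So $\Im(\overline{G_x}G_h)\neq0$ almost surely, a contradiction.

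(b) Here we let $\delta\to0$ as well. Rotate $z$ so that $x=z+th$, where $t=\dist(x,z)$, $\|h\|=1$ and $\ip zh$ is real. The case $t=0$ is immediate. With $u=Az$ and $w=Ah$,
\[
\|T(x)-z\|\leq\nu+\Big(\frac1m\sum_j\big||u_j|\ph(u_j+tw_j)-u_j\big|^2\Big)^{1/2}.
\]
The point $|u_j|\ph(u_j+tw_j)$ is nearest to $u_j+tw_j$ on the circle of radius $|u_j|$. So each modulus in the sum is at most $2t|w_j|$. Also $\ph(1+\zeta)=1+i\Im\zeta+O(|\zeta|^2)$ for $|\zeta|\leq1/2$. Fix $0<\eta<1/2$. Once $t\leq\eta^2$, each modulus is at most
\[
t\Big(\big|\Im\big(w_j\overline{\ph(u_j)}\big)\big|+C\eta|w_j|+2|w_j|\mathbf 1\{|u_j|<\eta|w_j|\}\Big).
\]
The correlation $\kappa$ of $G_z$ and $G_h$ is real, so $\E(\Im(G_h\overline{\ph(G_z)}))^2=(1-\kappa^2)/2\leq1/2$. The limiting root mean squares of the other two terms tend to zero with $\eta$. Since $1/\sqrt2<3/4$, this is a contradiction. We have now fixed $\delta$, and in the remaining parts only $\epsilon$ is decreased.

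(c) Suppose that $x$ is a stable fixed point with $\dist(x,z)\geq\delta$, and put $u=x/\|x\|$. By \eqref{eq:support}, $\|x\|=\phi(u)\to\E|G_z||G_u|$. Rotate $z$ so that $\ip uz\geq0$, and let $\ip uz\to\cos\theta$ with $\theta\in[0,\pi/2]$. If $\theta=0$, then $\|x\|\to1$ and $\dist(x,z)\to0$, which is excluded.

So $\theta>0$. Let $v$ be the normalized component of $z$ orthogonal to $u$. Then $G_z=G_u\cos\theta+G_v\sin\theta$, with $G_u,G_v$ independent. The identity $\ip v{T(x)}=0$ gives, in the limit,
\[
\E\Big[\big||G_u|\cos\theta+G\sin\theta\big|\Re G\Big]=0,\qquad G=G_v\overline{\ph(G_u)} .
\]
Here $G\sim CN(0,1)$ is independent of $|G_u|$. Pairing $G$ with $-\overline G$ shows that the expectation is strictly positive for $0<\theta<\pi/2$. Thus $\theta=\pi/2$. Then $G_z$ and $G_u$ are independent, and $\|x\|\to\pi/4$.

By stability and \eqref{eq:trace} with $h=z$, for every $K>0$,
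\[
\frac1m\sum_jy_j\min\Big(K,\frac{|a_j^*z|^2}{|a_j^*u|+1/K}\Big)\leq2\|x\| .
\]
Pass to the limit and then let $K\to\infty$. This gives $\E|G_z|^3\,\E|G_u|^{-1}\leq\pi/2$. The left side equals $\Gamma(5/2)\Gamma(1/2)=3\pi/4$, a contradiction.

(d) Let $h$ be a unit vector at which the quadratic form of $Y-e^{-1}(I+zz^*)$ has the largest modulus. The indicators of $y_j\geq\|y\|/\sqrt m$ and of $|a_j^*z|\geq1$ differ on a vanishing fraction of the indices. By uniform integrability,
\[
h^*Yh\to\E\big[\mathbf 1\{|G_z|\geq1\}|G_h|^2\big]=e^{-1}\big(1+\lim|\ip zh|^2\big).
\]
So the norm in (d) tends to zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ae}]
In this proof, constants may depend on $A$ and $y$. Taking $h=ix$ in the hypothesis shows that $\phi$ is a norm. The hypothesis also shows that $\phi(x+h)=\phi(x)+\phi(h)$ forces $h\in\R x$ when $x\neq0$. So the unit ball of $\phi$ is strictly convex. By \eqref{eq:support}, $T(x)\neq0$ for $x\neq0$.

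\emph{Step 1: every orbit converges.} The set $\mathcal B=\{A^*w/m:|w_j|\leq y_j\text{ for all }j\}$ is compact, convex and semialgebraic. The point $T(x)$ maximizes $\Re\ip\cdot x$ over $\mathcal B$. For $k\geq2$ we have $x^{(k)}\in\mathcal B$, so $\Re\ip{x^{(k+1)}-x^{(k)}}{x^{(k)}}\geq0$. Hence
\[
\|x^{(k+1)}\|^2\geq\|x^{(k)}\|^2+\|x^{(k+1)}-x^{(k)}\|^2 .
\]
Let $f=-\|\cdot\|^2/2$ on $\mathcal B$ and $f=+\infty$ elsewhere. The vector $x^{(k)}$ is normal to $\mathcal B$ at $x^{(k+1)}$, so $x^{(k)}-x^{(k+1)}\in\partial f(x^{(k+1)})$. By Lemma~\ref{lem:dyn}(a), the orbit converges. For $x^{(1)}\neq0$ its limit $x^{(\infty)}$ is nonzero, because the norms do not decrease from $k=2$ on.

\emph{Step 2: the map on the sphere.} Let $\Sigma$ be the unit sphere, and let $\Sigma_0$ be its set of regular points, which is open and has full measure. The normalized iterates follow the map $\hat T=T/\|T\|$. By \eqref{eq:support}, $x/\phi(x)$ maximizes $\Re\ip{\hat T(x)}\cdot$ over the unit ball of $\phi$. The maximizer is unique by strict convexity. Therefore $\hat T$ is injective on $\Sigma$.

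For $x\in\Sigma_0$, the Hessian $\nabla^2\phi(x)$ annihilates $x$ and preserves the real tangent space of $\Sigma$ at $x$. Let $\mathcal H_x$ be its restriction to that space. The weights $y_j/|a_j^*x|^3$ in \eqref{eq:hess} are bounded below on $\Sigma_0$. By the hypothesis and compactness, $\sum_{j\in\mathcal I}(\Im(\overline{a_j^*x}\,a_j^*h))^2$ has a positive minimum over unit vectors $x,h$ with $\Re\ip xh=0$. Thus $\mathcal H_x\succeq cI$ uniformly on $\Sigma_0$.

The derivative of $\hat T$ at $x$ is $\mathcal H_x/\|T(x)\|$, followed by the projection onto the tangent space at $\hat T(x)$. This projection multiplies volume by $\Re\ip x{\hat T(x)}$. Hence the Jacobian of $\hat T$ is
\[
\frac{\phi(x)\det\mathcal H_x}{\|T(x)\|^{2n}}\geq c\tr\mathcal H_x=\frac cm\sum_{j\in\mathcal I}\frac{y_j\|a_j\|^2}{|a_j^*x|}>0,
\]
where the trace is computed from \eqref{eq:trace}. So $\hat T$ is a local diffeomorphism on $\Sigma_0$, and preimages of null sets under $\hat T$ are null. In particular, almost every orbit stays in $\Sigma_0$.

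\emph{Step 3: irregular limits.} By the last display, $\Sigma\setminus\Sigma_0$ has an open neighborhood $\mathcal W$ such that the Jacobian is at least $2$ on $\mathcal W\cap\Sigma_0$. Let $\mathcal E$ be the Borel set of points whose whole forward orbit lies in $\mathcal W\cap\Sigma_0$. Then $\hat T(\mathcal E)\subset\mathcal E$. Injectivity and the change of variables formula give
\[
2\operatorname{vol}(\mathcal E)\leq\operatorname{vol}(\hat T(\mathcal E))\leq\operatorname{vol}(\mathcal E).
\]
So $\mathcal E$ is null. An orbit in $\Sigma_0$ with an irregular limit eventually enters $\mathcal E$, so such orbits start in a null set.

\emph{Step 4: unstable limits.} If $x^{(\infty)}$ is regular, then it is a fixed point of $T$ by continuity. Its normalization is a fixed point of $\hat T$. By homogeneity, the derivative of $\hat T$ there is the restriction of $\nabla^2\phi(x^{(\infty)})$ to the tangent space. If $x^{(\infty)}$ is not stable, this derivative has an eigenvalue larger than one. Each such fixed point of $\hat T$ has a neighborhood as in Lemma~\ref{lem:dyn}(b), and countably many of these neighborhoods cover all such points. An orbit that converges to one of these points eventually stays in one of the countably many neighborhoods. These orbits therefore also start in a null set.
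\end{proof}

\subsection{Auxiliary Lemmas}\label{sec:aux}
\begin{lemma}[Talagrand's inequality, {\cite[Theorem 2.1.13]{Tao}}]\label{lem:tal}
Let $d$ have independent complex entries of modulus at most one. Let $G$ be a convex $1$-Lipschitz real function on the unit polydisc. Then $\Pr(|G(d)-\E G(d)|>t)\leq Ce^{-ct^2}$ for all $t>0$.
\end{lemma}
The reference treats functions on the whole space. The formula $\inf_w(G(w)+\|\cdot-w\|)$ extends $G$ to such a function.

\begin{lemma}\label{lem:chaos}
Let $D$ be a diffuser, let $P$ be a fixed orthogonal projection on $\C^m$, and put $B=DPD^*-\diag(P)$. For fixed $p,q$ and $t\geq1$, with probability at least $1-Ce^{-t}$,
\[
|p^*Bq|\leq C\sqrt t\Big(\sum_{j,l}|p_j|^2|P_{jl}|^2|q_l|^2\Big)^{1/2}+Ct\|p\|_\infty\|q\|_\infty .
\]
For large $m$, with probability at least $1-\exp(-cm^{1/10})$, all entries of $FBF^*$ have modulus at most $m^{-9/20}$.
\end{lemma}
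\begin{proof}
The Hanson--Wright inequality in the form of \cite{Adam} applies to every centered real random vector $X$ with the concentration property of Lemma~\ref{lem:tal}. It states that $|X^TQX-\E X^TQX|\leq C(\sqrt t\|Q\|_F+t\|Q\|)$ with probability at least $1-2e^{-t}$. Now $p^*Bq$ is a centered quadratic form in the diagonal of $D$. Its matrix $(\overline{p_j}P_{jl}q_l)$ has norm at most $\|p\|_\infty\|q\|_\infty$. Separating real and imaginary parts gives the first claim.

If $p,q$ are columns of $F^*$, the bound is at most $C\sqrt{t/m}+Ct/m$. Take $t=cm^{1/10}$ and a union bound over the $m^2$ entries.
\end{proof}

\begin{lemma}[Maurey's sampling argument]\label{lem:maurey}
Let $g_1,\dots,g_r$ be complex vectors, with $r\leq2m$. Let $\xi=\sum_jc_jg_j$ with $\sum_j|c_j|\leq R$. Then $\xi$ is the mean of a random vector with values in $\{2R\omega g_j:\omega^4=1,\ j\leq r\}$. For $1\leq k\leq m$, there are at most $(25m/k)^k$ averages of $k$ elements of this set, with repetition allowed.
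\end{lemma}
\begin{proof}
Use the positive and negative parts of $\Re c_j/(2R)$ and $\Im c_j/(2R)$ as probabilities. Divide the remaining probability equally between $\pm2Rg_1$. The number of averages is at most $\binom{8m+k-1}k\leq(9em/k)^k$.
\end{proof}

\begin{lemma}\label{lem:limit}
Consider a sequence of matrices with $A^*A=mI$ and $\Delta(A)\to0$. Fix $r$, and for each matrix take unit vectors $x_1,\dots,x_r$ whose inner products converge along the sequence. Let $G=(G_{x_1},\dots,G_{x_r})$ be the centered circular Gaussian vector with $\E\overline{G_{x_k}}G_{x_l}=\lim\ip{x_k}{x_l}$. Then the empirical laws of $(a_j^*x_1,\dots,a_j^*x_r)$, $1\leq j\leq m$, converge weakly to the law of $G$, and their squared norms are uniformly integrable. Consequently, the empirical averages of $\psi$ converge to $\E\psi(G)$ for every Borel function $\psi$ of at most quadratic growth that is almost surely continuous at $G$.
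\end{lemma}
\begin{proof}
Each coordinate has second moment one, so the laws are tight. Apply the definition of $\Delta$ to $\sum_k\zeta_kx_k$. It shows that any weak limit has the same characteristic function as $G$ near the origin. The limit therefore has the same moments as $G$, and these determine its law. The second moments also converge to those of $G$, which gives uniform integrability.
\end{proof}

\begin{lemma}[{\cite[Theorem 2.9]{ABS}} and {\cite[Theorem III.7]{Shub}}]\label{lem:dyn}
(a) Let $f:\R^d\to\R\cup\{+\infty\}$ be semialgebraic and continuous on its domain, and let this domain be compact. Suppose that a sequence in the domain satisfies
\[
f(x_{k+1})+\alpha\|x_{k+1}-x_k\|^2\leq f(x_k),
\]
and that the limiting subdifferential $\partial f(x_{k+1})$ contains a vector of norm at most $\beta\|x_{k+1}-x_k\|$, for fixed $\alpha,\beta>0$. Then the sequence converges.

(b) Let $p$ be a fixed point of a smooth local diffeomorphism whose derivative at $p$ has an eigenvalue of modulus larger than one. Then $p$ has an open neighborhood such that the points whose forward orbits stay in it lie in a $C^1$ submanifold of positive codimension.
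\end{lemma}

\section{Proof of Theorem~\ref{thm:neg}}\label{sec:neg}
\begin{proof}[Proof of part (a)]
It is enough to prove the bound $3\eta\sqrt m$ for $\eta<1/4$. Let $v=n^{-1/2}FO(1,\dots,1)^T$, and let $\tau_t$ be the cyclic shift by $t$. For each $t$ there is a unit vector $z_t$ with $FD_1Oz_t=\tau_tv$. The vector $v$ is a Dirichlet kernel, and $|v_k|\leq\sqrt{m/n}/(2|k|)$ for $0<|k|\leq m/2$. With $R=\lceil m/(n\eta^2)\rceil$, the part of $v$ outside $[-R,R]$ has norm at most $\eta$.

Cut the unit circle into at most $7/\eta$ arcs of length at most $\eta$. For small $c_\eta$, the assumption $n\leq m\leq c_\eta n\log m$ forces $m$ to be large and gives
\[
(7/\eta)^{2R+1}\leq\sqrt m<\lfloor m/(2R+1)\rfloor .
\]
By the pigeonhole principle, there are disjoint windows $t+[-R,R]$ and $t'+[-R,R]$ on which corresponding entries of $D_2$ differ by at most $\eta$. Then
\[
\|\tau_{-t}D_2\tau_tv-\tau_{-t'}D_2\tau_{t'}v\|\leq3\eta.
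\]
Shifts preserve Fourier magnitudes, so $\||Az_t|-|Az_{t'}|\|\leq3\eta\sqrt m$. Finally, $|\ip{z_t}{z_{t'}}|=|\ip{\tau_tv}{\tau_{t'}v}|\leq2\eta$, so $\dist(z_t,z_{t'})\geq1$.
\end{proof}

\begin{proof}[Proof of part (b)]
We show that the iteration is trapped on the side of a barrier that contains the first basis vector $e_1$.

\emph{Step 1: approximate independence.} Let $\Phi$ be as in Lemma~\ref{lem:second}, in dimension $n$. We claim that for each $R\geq1$, if $n,L\geq C_R$, then with probability at least $1-Ce^{-n}$,
\begin{equation}\label{eq:indep}
\big|\Phi(\alpha z+x)-e^{-|\alpha|^2/4}\Phi(x)\big|\leq1/R\quad\text{whenever }|\alpha|\leq R,\ \|x\|\leq R,\ \ip zx=0.
\end{equation}
Given $\lambda\geq1$, let $S=\{j:|x_j|>\lambda/\sqrt n\}$, so that $\|P_Sz\|\leq R/\lambda$. Put $p=P_Sx$ and $q=P_{S^c}(\alpha z+x)$. Then $\hgt(q)\leq\lambda+R$ and $\|q\|\leq2R$. Also
\[
\|\alpha z+x-p-q\|\leq R^2/\lambda,\qquad\|q\|^2=|\alpha|^2+\|P_{S^c}x\|^2+O_R(1/\lambda).
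\]
Apply Lemma~\ref{lem:second} with $t=C_{R,\lambda}n$ to the pairs $(\alpha,x)$ in a $1/\lambda$-net, and to the corresponding pairs $(0,x)$. This bounds the left side of \eqref{eq:indep} uniformly by $C_R/\lambda+C_{R,\lambda}(n^{-1/2}+L^{-1/2})$. Choosing $\lambda$ large and then $n,L$ large proves the claim.

\emph{Step 2: the barrier.} For $a,r\geq0$,
\begin{equation}\label{eq:circle}
\frac1{2\pi}\int_0^{2\pi}|ae^{i\theta}+r|\,d\theta\leq\frac{1+r^2}2+\frac{a^2}4+Ca^3 .
\end{equation}
If $a\geq1/4$ or $r\leq1/2$, this follows by bounding the left side by $\sqrt{r^2+a^2}$. Otherwise the left side is $r+a^2/(4r)+O(a^3)$, and we use $a^2(1-r)/(4r)\leq(1-r)^2/2+a^4/8$.

Consider any sequence of matrices that satisfy \eqref{eq:indep} with $R\to\infty$, together with unit vectors $x\perp z$. Along a subsequence, the empirical law of $(a_j^*z,a_j^*x)$ converges to the law of a pair $(G,X)$. By \eqref{eq:indep}, $G\sim CN(0,1)$ is independent of $X$, and $\E|X|^2\leq1$ by Fatou's lemma. The values $|a_j^*z|^2$ have mean one and are thus uniformly integrable. All entries of $Ae_1$ have modulus one, so $\phi(e_1)\to\E|G|=\sqrt\pi/2$. For $0<\kappa<1$, \eqref{eq:circle} and $\E|G|^3=\frac32\E|G|$ give
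\[
\phi\big(\kappa z+\sqrt{1-\kappa^2}\,x\big)\to\E\Big[|G|\big|\kappa G+\sqrt{1-\kappa^2}X\big|\Big]\leq\frac{\sqrt\pi}2\Big(1-\frac{\kappa^2}8\Big)+C\kappa^3 .
\]
Fix $\kappa\leq1/2$ so small that the right side is less than $\sqrt\pi/2$. Since the sequence was arbitrary, there is an absolute $R$ for which \eqref{eq:indep} implies
\[
\phi(e_1)>\gamma:=\max\{\phi(x):\|x\|=1,\ |\ip zx|=\kappa\}.
\]

\emph{Step 3: trapping.} Let $\Omega$ be the set of unit vectors with $|\ip zx|<\kappa$ and $\phi(x)>\gamma$. It is open in the sphere, and it contains $e_1$ when $n>\kappa^{-2}$. Let $x\in\Omega$, and let $x'$ lie on the short great circle arc from $x$ to $T(x)/\|T(x)\|$. By \eqref{eq:support},
\[
\phi(x')\geq\Re\ip{T(x)}{x'}\geq\Re\ip{T(x)}x=\phi(x)>\gamma .
\]
So the arc never meets the set $|\ip z{x'}|=\kappa$, and its endpoint lies in $\Omega$. The cone over $\Omega$ is the required set of starting points.
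\end{proof}

\section{Discussions}
Two diffusers in series and one exposure with $O(n)$ pixels suffice for alternating minimization to recover every signal stably from almost every start. Theorem~\ref{thm:random} may also be useful outside phase retrieval. With Lemma~\ref{lem:limit}, it shows that for $m\geq C_\eta n$, with high probability, $m^{-1}\|Ax\|_1$ lies within $\eta\|x\|$ of $\frac{\sqrt\pi}2\|x\|$ for all $x$. This is an almost isometric embedding of complex $\ell_2^n$ into $\ell_1^{O(n)}$ that is computed by three Fourier transforms.

Three questions remain open. First, our constant $M$ is far above the ratios seen in experiments, and the sharp threshold is unknown. Second, we have no bound on the number of iterations that a random start needs to reach the region of linear convergence. Third, Theorem~\ref{thm:neg} does not exclude that shallower cascades or parallel phase masks recover a typical signal from most starting points, as experiments suggest. For parallel masks, a proof would have to show that the trapping regions have small measure.

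\end{document}
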